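\documentclass[12pt, reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mlt}{Mlt}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ann}{Ann}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ld}{\backslash}
\newcommand{\inv}{^{-1}}
\newcommand{\sbl}[1]{\langle#1\rangle}
\newcommand{\setof}[2]{\{#1\,|\,#2\}}
\newcommand{\E}{\mathcal{E}}

\title{Automorphic loops are abelian-by-Moufang}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every automorphic loop, finite or infinite, is an extension of an abelian group by a Moufang loop. In particular, simple automorphic loops of any cardinality are groups. We then use this structure to prove the Sylow theorems (existence, containment and conjugacy) for all finite automorphic loops, and Hall's theorems for the solvable ones. The classification of finite simple groups is not used.
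\end{abstract}

\maketitle

\section{Introduction}

In a group, every conjugation is an automorphism. The loops with the corresponding property, now called automorphic loops, were introduced by Bruck and Paige \cite{BP} in 1956.

Two sources of examples are known. The first consists of Moufang loops, such as groups and commutative Moufang loops. These are well understood: by Kinyon, Kunen and Phillips \cite{KKP}, the diassociative automorphic loops are exactly the Moufang loops that are commutative of exponent $3$ modulo the nucleus. The second consists of loops built on top of a module. For instance, Jedli\v{c}ka, Kinyon and Vojt\v{e}chovsk\'y \cite{JKV3}, after proving that finite commutative automorphic $p$-loops are nilpotent for odd $p$, extended $GF(p)^2$ by $GF(p)$ to obtain automorphic loops of order $p^3$ with trivial nucleus.

We show that a Moufang loop on top of an abelian group is the general picture.

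\begin{theorem}\label{Th:Main}
Let $Q$ be an automorphic loop, and let $I(Q)$ be the subloop generated by the elements $(xy\cdot y\inv)/x$ for $x$, $y\in Q$. Then $I(Q)$ is an abelian group, it is normal in $Q$, and $Q/I(Q)$ is a Moufang loop.
\end{theorem}

The substance of Theorem \ref{Th:Main} is that $I(Q)$ is an abelian group. Neither layer can be simplified in the obvious way. Commutative Moufang loops show that the quotient need not be a group. In the loops of order $p^3$ from \cite{JKV3} we have $I(Q)\cong GF(p)^2$, so $I(Q)$ need not be central or even nuclear.

Earlier structure theorems concern finite loops that are commutative or of restricted order. Automorphic loops of odd order are solvable and satisfy the Lagrange and Cauchy theorems \cite{KKPV}. The latter two theorems also hold for finite commutative automorphic loops \cite{JKV1}. Finite commutative automorphic loops and finite automorphic $2$-loops are solvable \cite{GKN}, with a proof that rests on the classification of finite simple groups. Computer searches exclude nonassociative simple automorphic loops of order less than $4096$ \cite{JKNV,Lectures}. Problem 1 of \cite{GKN} asks whether any such loop exists, finite or not. Theorem \ref{Th:Main} answers this as well.

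\begin{corollary}\label{Cr:Main}
Let $Q$ be an automorphic loop.
\begin{enumerate}
\item[(i)] If $Q$ is simple, then $Q$ is a group.
\item[(ii)] If $Q$ is commutative and finitely generated, then $Q$ is solvable.
\item[(iii)] If $Q$ is finite of order prime to $3$, then its associator subloop is an abelian group. If $Q$ is also commutative, then $Q''=1$.
\end{enumerate}
\end{corollary}

The other main problem in the finite theory, according to Nagy \cite{Nagy}, is the Sylow theorems. Greer \cite{Greer} obtained Sylow and Hall subloops in commutative automorphic loops of odd order. We treat the general case. For a set of primes $\pi$, a \emph{$\pi$-subloop} is a subloop whose order is a $\pi$-number. It is a \emph{Hall $\pi$-subloop} of $Q$ if its order is the $\pi$-part of $|Q|$.

\begin{theorem}\label{Th:Sylow}
Let $Q$ be a finite automorphic loop and $\pi$ a set of primes. Assume that $|\pi|=1$ or that $Q$ is solvable. Then $Q$ has a Hall $\pi$-subloop $P$ such that every $\pi$-subloop of $Q$ is mapped into $P$ by some inner mapping of $Q$.
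\end{theorem}

The Lagrange and Cauchy theorems for finite automorphic loops follow (Corollary \ref{Cr:Lagrange}).

\subsection{Background}

Our general reference is \cite{Bruck}. Mappings act on the right, and $g^h=h\inv gh$. In a loop $Q$ the translations are the permutations $L_x:y\mapsto xy$ and $R_x:y\mapsto yx$, and the divisions are $x\ld y=yL_x\inv$ and $y/x=yR_x\inv$. Juxtaposition binds more strongly than the dot.

The translations generate the \emph{multiplication group} $\Mlt Q$, in which the stabilizer of $1$ is the \emph{inner mapping group} $\Inn Q$. The loop is \emph{automorphic} if $\Inn Q\le\Aut Q$. This property passes to subloops and quotients. A subloop is \emph{normal} if it is invariant under $\Inn Q$, so characteristic subloops of automorphic loops are normal. Normal subloops correspond to the equivalence relations on $Q$ that are invariant under $\Mlt Q$.

The \emph{associator} $(x,y,z)$ is defined by $xy\cdot z=(x\cdot yz)(x,y,z)$. For subsets $X$, $Y$, $Z$ we write $(X,Y,Z)=1$ if all the corresponding associators are trivial. The \emph{middle nucleus} is the group $N_\mu(Q)=\setof{n}{(Q,n,Q)=1}$. The \emph{nucleus} $N(Q)$ consists of the elements that have the analogous property in all three positions. The \emph{associator subloop} $A(Q)$ and the \emph{derived subloop} $Q'$ are the smallest normal subloops whose quotients are, respectively, a group and an abelian group. A loop is \emph{solvable} if its derived series reaches $1$.

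\subsection{Summary}

Our basic tool goes back to Bruck and Paige \cite{BP}: the fixed points of an inner mapping form a subloop, so many identities need only be checked on generators. After the preliminaries of \S\ref{Sc:Prelim}, we apply it in \S\ref{Sc:Two} to translations based at arbitrary points, and obtain the following substitute for diassociativity.

\begin{theorem}\label{Th:Two}
Let $Q$ be an automorphic loop and $S$ a subloop generated by two elements. Then $(Q,S',S)=1$. In particular, $S'\le N_\mu(S)$.
\end{theorem}

In \S\ref{Sc:Exchange} we turn this statement about three variables into statements about four. Theorem \ref{Th:Main} and Corollary \ref{Cr:Main} are proved in \S\ref{Sc:Proofs}, and Theorem \ref{Th:Sylow} in \S\ref{Sc:Sylow}. Some questions are collected in \S\ref{Sc:Problems}.

\section{Preliminaries}\label{Sc:Prelim}

From now on, $Q$ is an automorphic loop.

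\begin{proposition}[\cite{BP,JKNV}; see {\cite[\S2]{KKPV}}]\label{Pr:Basic}
The loop $Q$ is power-associative, and for each $x\in Q$ the translations $L_{x^i}$, $R_{x^j}$ $(i,j\in\mathbb Z)$ all commute. Moreover, $(xy)\inv=y\inv x\inv$. Hence the inversion $J:x\mapsto x\inv$ satisfies $R_x^J=L_{x\inv}$ and normalizes $\Mlt Q$.
\end{proposition}

\begin{proposition}[{\cite[Thm. 1, Cor. 2]{KKP}}]\label{Pr:KKP}
If every two elements of $Q$ generate a group, then $Q$ is Moufang and $Q/N(Q)$ is commutative of exponent dividing $3$.
\end{proposition}

\begin{proposition}[{\cite[Ch. VIII and Lem. VII.5.5]{Bruck}}]\label{Pr:Bruck}\leavevmode
\begin{enumerate}
\item[(i)] Finitely generated commutative Moufang loops are centrally nilpotent, and simple commutative Moufang loops are cyclic groups. A finite commutative Moufang loop of exponent $3$ has order a power of $3$.
\item[(ii)] If all commutators of a Moufang loop lie in its nucleus, then $(x^k,y,z)=(x,y,z)^k$ for all integers $k$.
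\end{enumerate}
\end{proposition}

We will use the inner mappings
\begin{gather*}
R_{x,y}=R_xR_yR_{xy}\inv,\qquad L_{x,y}=L_xL_yL_{yx}\inv,\qquad C_{x,y}=L_xR_yL_x\inv R_y\inv,\\
T_x=R_xL_x\inv,\qquad E_x=R_xR_{x\inv}=R_{x,x\inv}=E_{x\inv}.
\end{gather*}
Thus
\[
zx\cdot y=zR_{x,y}\cdot xy,\qquad xz\cdot y=x(zC_{x,y}\cdot y),\qquad zx=x\cdot zT_x.
\]
Since $J$ commutes with automorphisms, $L_{x,y}=L_{x,y}^J=R_{x\inv,y\inv}$.

For $\varphi\in\Aut Q$ we have $R_x^\varphi=R_{x\varphi}$ and $L_x^\varphi=L_{x\varphi}$, so $R_{x,y}^\varphi=R_{x\varphi,y\varphi}$, and likewise for the other mappings above. In particular, \emph{an automorphism commutes with the translations by its fixed points}. Note also that the elements commuting with $x$ form the subloop $\Fix(T_x)$.

The next lemma will mostly be used without reference.

\begin{lemma}\label{Lm:Assoc}\leavevmode
\begin{enumerate}
\item[(i)] If two entries of $(x,y,z)$ are fixed, then the values of the third entry for which $(x,y,z)=1$ form a subloop. In particular, $xE_y=x$ if and only if $(x,y,y)=1$.
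\item[(ii)] We have $(x,y,x)=1$. Also, $(x,y,z)=1$ if and only if $(z,y,x)=1$.
\item[(iii)] If $(x,n,y)=1$ and $S=\sbl{x,y}$, then $(S,n,S)=1$.
\item[(iv)] If $(x,y,y)=(y,x,x)=1$, then $\sbl{x,y}$ is a group.
\end{enumerate}
\end{lemma}

\begin{proof}
The three sets in (i) are $\Fix(R_{y,z})$, $\Fix(C_{x,z})$ and $\Fix(L_{y,x})$, and $xE_y=x$ means $(x,y,y\inv)=1$. The first part of (ii) says that $L_x$ and $R_x$ commute. If $(x,y,z)=1$, then inversion gives $(z\inv,y\inv,x\inv)=1$, and (i) removes the inverses. By (i), it is enough to check (iii) and (iv) on generators, where they follow from (ii).
\end{proof}

\begin{lemma}
For all $x$, $y\in Q$ and $\varphi\in\sbl{T_y,E_y}$,
\begin{align}
yR_{x,y}&=y\quad\text{and}\quad R_{x\varphi,y}=R_{x,y},\label{Eq:Fix}\\
C_{x,y}&=T_x\inv R_{x,y}R_{y,x}\inv T_x,\label{Eq:C}\\
T_{xy}&=R_{y,x}\inv T_xT_yL_{y,x},\label{Eq:T}\\
E_{xy}&=R_{x,y}\inv E_xR_{y\inv,x\inv}\inv E_y.\label{Eq:E}
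\end{align}
\end{lemma}

\begin{proof}
As $(y,x,y)=1$, the automorphism $R_{x,y}$ fixes $y$ and therefore commutes with $\varphi$. Since $y\varphi=y$, we get $R_{x\varphi,y}=R_{x,y}^\varphi=R_{x,y}$.

Put $y'=yT_x\inv$, so that $y'x=xy$. Using $L_x=T_x\inv R_x$ and \eqref{Eq:Fix}, we find
\[
L_xR_y=T_x\inv R_{x,y}R_{xy},\qquad R_yL_x=T_x\inv R_{y'}R_x=T_x\inv R_{y,x}R_{xy}.
\]
This gives \eqref{Eq:C}. It also gives $L_{y,x}L_{xy}=L_yL_x=T_y\inv T_x\inv R_{y,x}R_{xy}$, which is \eqref{Eq:T}.

Finally, let $z=(xy)\inv=y\inv x\inv$ and $g=R_y\inv R_{x\inv}$. Then $gR_z\inv$ fixes $1$ and $xy$, so it is an automorphism fixing $z$. Hence $g$ commutes with $R_z$, and
\[
R_yR_z=R_{x\inv}R_zR_{x\inv}\inv R_y=R_{x\inv}R_{y\inv,x\inv}\inv E_y.
\]
Substituting this into $E_{xy}=R_{x,y}\inv R_xR_yR_z$ yields \eqref{Eq:E}.
\end{proof}

For $\varphi\in\Aut Q$ and $x\in Q$, put
\[
[x,\varphi]=(x\varphi)/x,\qquad\text{so that}\qquad x\varphi=[x,\varphi]\,x.
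\]
Then $I(Q)$ is generated by the elements $[x,E_y]$. It is characteristic, and it is the smallest normal subloop modulo which all the $E_y$ are trivial. By Lemma \ref{Lm:Assoc} and Proposition \ref{Pr:KKP}, the loop $Q/I(Q)$ is Moufang. Clearly $I(Q)\le A(Q)\le Q'$, and $I(S)\le I(Q)$ for every subloop $S$.

\section{Subloops with two generators}\label{Sc:Two}

Since $\Inn Q$ consists of automorphisms, the right translations can be moved to any base point. For $u$, $w\in Q$, choose $g\in\Mlt Q$ with $1g=u$ and put
\[
\rho(u,w)=g\inv R_{wg\inv}\,g.
\]
This does not depend on the choice of $g$, and $\rho(u,w)^k=\rho(uk,wk)$ for all $k\in\Mlt Q$. Taking $g=R_u$ and using Proposition \ref{Pr:Basic}, we obtain
\begin{equation}\label{Eq:Rho}
\rho(1,w)=R_w,\qquad \rho(u,1)=R_{u\inv},\qquad 1\rho(u,w)=u\inv w.
\end{equation}
Define
\[
h(u,v,w)=\rho(u,v)\rho(v,w)\rho(u,w)\inv,\qquad\text{so that}\qquad h(1,v,w)=R_{w/v,\,v}.
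\]
Write $(u,v)\perp(w,w')$ if $h(u,v,w)=h(u,v,w')$. Equivalently,
\begin{equation}\label{Eq:Perp}
\rho(u,w)\inv\rho(u,w')=\rho(v,w)\inv\rho(v,w').
\end{equation}
When either pair is fixed, $\perp$ is an equivalence relation between the entries of the other pair. It is also preserved when an element of $\Mlt Q$ is applied to all four entries.

\begin{lemma}\label{Lm:PerpSubloop}
For all $w$, $w'\in Q$, the set $\setof{v\in Q}{(1,v)\perp(w,w')}$ is a subloop.
\end{lemma}

\begin{proof}
We have $\rho(v,w)=R_w\inv\rho(v/w,1)R_w$, and so
\[
x\rho(v,w)=(x/w)(v/w)\inv\cdot w=v\mu(x,w),\qquad\text{where}\quad \mu(x,w)=R_w\inv JL_{x/w}R_w.
\]
Let $k=R_w\inv R_{w'}$. By \eqref{Eq:Perp}, $(1,v)\perp(w,w')$ means $\rho(v,w)k=\rho(v,w')$. This says that $v$ is fixed by $\mu(x,w)k\mu(x,w')\inv$ for every $x\in Q$. These permutations lie in $\Mlt Q$, because $J$ occurs twice in each of them. They fix $1$, because $(1,1)\perp(w,w')$. Hence they are automorphisms.
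\end{proof}

\begin{lemma}\label{Lm:PerpPairs}
Let $S=\sbl{a,b}$. Then $(u,v)\perp(ab,ba)$ and $(u,v)\perp(a,aE_b)$ for all $u$, $v\in S$.
\end{lemma}

\begin{proof}
By transitivity we may take $u=1$, and by Lemma \ref{Lm:PerpSubloop} we need only let $v$ run through a generating set of $S$. By \eqref{Eq:Fix},
\begin{equation}\label{Eq:Perp1}
(1,v)\perp(w,w\varphi)\qquad\text{for all } v,w\in Q\text{ and }\varphi\in\sbl{T_v,E_v}.
\end{equation}
Since $(ab)T_a=ba$ and $(ba)T_b=ab$, both $v=a$ and $v=b$ satisfy $(1,v)\perp(ab,ba)$. This proves the first claim.

The automorphism $h=h(1,v,w)$ fixes $v$, so $h(1,v,wh)=h^h=h$. Thus $(1,v)\perp(w,wh)$. By invariance under $\Mlt Q$,
\[
(u,v)\perp(w,\,wh(u,v,w))\qquad\text{for all }u,v,w\in Q.
\]
Take $(u,v,w)=(a\inv,b,1)$ and apply $R_a=\rho(a\inv,1)$ to all four entries. By \eqref{Eq:Rho}, the last entry becomes $1\rho(a\inv,b)\rho(b,1)=ab\cdot b\inv=aE_b$. Therefore $(1,ba)\perp(a,aE_b)$. Also $(1,b)\perp(a,aE_b)$ by \eqref{Eq:Perp1}, and $S=\sbl{b,ba}$.
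\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Two}]
Let $S=\sbl{a,b}$. For $w$, $w'\in S$, write $w\sim w'$ if $(u,v)\perp(w,w')$ for all $u$, $v\in S$. This equivalence relation is invariant under $\Mlt S$, so it is a congruence of $S$. Lemma \ref{Lm:PerpPairs} gives $ab\sim ba$, $a\sim aE_b$ and $b\sim bE_a$. By Lemma \ref{Lm:Assoc}, $S/{\sim}$ is an abelian group.

Thus $ms\sim s$ for all $m\in S'$ and $s\in S$, and so
\[
R_{m,s}=h(1,s,ms)=h(1,s,s)=\id.\qedhere
\]
\end{proof}

\section{Annihilators and the exchange lemma}\label{Sc:Exchange}

For $n\in Q$, consider the subloop
\[
\Ann(n)=\setof{m\in Q}{(Q,n,m)=1}=\setof{m\in Q}{R_{n,m}=\id}.
\]
Theorem \ref{Th:Two} says that $S\le\Ann(n)$ whenever $S$ is $2$-generated and $n\in S'$. The next lemma supplies further elements of $\Ann(n)$.

\begin{lemma}\label{Lm:Ann}
If $(c,n,d)=1$, then $I(\sbl{c,d})\le\Ann(n)$.
\end{lemma}

\begin{proof}
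Let $S=\sbl{c,d}$, so that $(S,n,S)=1$. The elements $[a,C_{a,b}]$ with $a$, $b\in S$ generate a normal subloop of $S$. The quotient satisfies the identity $(a,a,b)=1$, so this subloop contains $I(S)$. It therefore suffices to show that $m=[a,C_{a,b}]$ lies in $\Ann(n)$. Since $m\in S'$, Theorem \ref{Th:Two} gives
\begin{equation}\label{Eq:ma}
(Q,m,a)=1.
\end{equation}
The automorphism $\varphi=R_{n,a}$ fixes $S$ pointwise, so it commutes with $C_{a,b}$. On the other hand, $C_{a,b}$ fixes $n$ and sends $a$ to $ma$. Hence $R_{n,ma}=\varphi^{C_{a,b}}=\varphi$.

Let $z\in Q$, and put $y=z\varphi\inv$, $C=C_{z,a}$ and $n'=nC\inv$. We have $z\cdot wa=(z\cdot wC\inv)a$ for every $w$, and $mC=m$ by \eqref{Eq:ma}. From $\varphi=R_{n,a}$ we get $yn\cdot a=z\cdot na=zn'\cdot a$, so $yn=zn'$. From $\varphi=R_{n,ma}$ and \eqref{Eq:ma} we then get
\[
(zn'\cdot m)a=yn\cdot ma=z(n\cdot ma)=z(nm\cdot a)=(z\cdot n'm)a.
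\]
Thus $(z,n',m)=1$. Applying $C$, we conclude that
\[
(zC_{z,a},\,n,\,m)=1\qquad\text{for all }z\in Q.
\]

It remains to see that $z\mapsto zC_{z,a}$ maps $Q$ onto $Q$. With $w=z\ld a$, we have
\[
zC_{z,a}\cdot a=z\ld(z^2a)=z^2w=zR_{z,w}\cdot a,\qquad w=z\inv z\cdot w=z\inv R_{z,w}\cdot a.
\]
Hence $zC_{z,a}=zR_{z,w}=((z\ld a)/a)\inv$, which is a bijective function of $z$.
\end{proof}

The equivalence below is a loop analog of a familiar linearization: if an automorphism $\gamma$ of a group satisfies $[x^\gamma,x]=1$ for all $x$, then $[x^\gamma,y]=[x,y^\gamma]$ for all $x$, $y$; see \cite{DSW}.

\begin{lemma}[Exchange lemma]\label{Lm:Exchange}
Let $b\in Q$ and $\gamma\in\{E_b,T_b\}$, and write $n_x=[x,\gamma]$. Then for all $c$, $t$, $x$, $y\in Q$,
\begin{gather}
n_{tc}=(n_t\cdot n_cT_t\inv)R_{t,c},\label{Eq:Cocycle}\\
(x,n_y,c)=1\quad\Longleftrightarrow\quad(x,n_c,y)=1.\label{Eq:Exchange}
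\end{gather}
\end{lemma}

\begin{proof}
For every $z\in Q$, the elements $n_z$ and $n_zT_z$ lie in $\sbl{b,z}'$. By Theorem \ref{Th:Two},
\begin{equation}\label{Eq:Tame}
(Q,n_z,\sbl{b,z})=1\qquad\text{and}\qquad(z,n_zT_z,Q)=1.
\end{equation}
Put $w=n_t\cdot n_cT_t\inv$. Then $n_tt\cdot n_c=(t\cdot n_tT_t)n_c=t(n_tT_t\cdot n_c)=wt$, and so
\[
(tc)\gamma=n_tt\cdot n_cc=(n_tt\cdot n_c)c=wt\cdot c=wR_{t,c}\cdot tc.
\]
This is \eqref{Eq:Cocycle}.

Let $U=\sbl{b,c,t}$ and $N=N_\mu(U)$. By \eqref{Eq:Tame} and Lemma \ref{Lm:Assoc}(ii), we have $(u,n_c,v)=1$ for all $u$, $v\in\{b,c,t\}$. Hence $n_c\in N$. Similarly $n_t\in N$. Since $N$ is normal in $U$, also $w\in N$. As $C_{t,c}$ fixes $N$ pointwise, \eqref{Eq:C} shows that $R_{t,c}$ and $R_{c,t}$ agree on $N$. Thus $n_{tc}=wR_{c,t}$.

For $n\in N$, the automorphism $R_{n,t}$ of $Q$ fixes $U$ pointwise. It therefore commutes with every $\psi\in\sbl{T_t,R_{c,t}}$. Such a $\psi$ fixes $t$, so $R_{n\psi,t}=R_{n,t}$. In particular,
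\[
R_{n_{tc},t}=R_{w,t}\qquad\text{and}\qquad R_{n_cT_t\inv,t}=R_{n_c,t}.
\]
Since $(x,n_t,t)=1$, it follows that
\[
(x,n_{tc},t)=1\iff(x,w,t)=1\iff(x,n_cT_t\inv,t)=1\iff(x,n_c,t)=1.
\]
Now let $t=y/c$. We have $(x,n_y,y)=(x,n_c,c)=1$, and any two of $y$, $t$, $c$ generate the same subloop. Therefore
\[
(x,n_y,c)=1\iff(x,n_y,t)=1\iff(x,n_c,t)=1\iff(x,n_c,y)=1.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lm:Square}
Let $b\in Q$ and write $n_x=[x,E_b]$. Then $(Q,n_y,n_z)=1$ and $[n_z,E_b]\in N_\mu(Q)$ for all $y$, $z\in Q$.
\end{lemma}

\begin{proof}
We have $(z,n_y,b)=1$ by \eqref{Eq:Tame}, and $n_z\in I(\sbl{z,b})$. So Lemma \ref{Lm:Ann} gives the first claim. By \eqref{Eq:Exchange}, we then have $(Q,[n_z,E_b],y)=1$ for every $y$.
\end{proof}

\section{Proofs of the Main Results}\label{Sc:Proofs}

In this section we write $I=I(Q)$. We prove first that $I$ is commutative and then that it is associative.

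\begin{lemma}\label{Lm:SIS}
If $S$ is a $2$-generated subloop of $Q$, then $(S',I,S)=1$.
\end{lemma}

\begin{proof}
Let $b$, $c$, $d\in Q$ and $\gamma\in\{E_b,T_b\}$. By \eqref{Eq:Tame} we have $(c,[c,\gamma],d)=1$, so Lemma \ref{Lm:Ann} gives
\begin{equation}\label{Eq:Step0}
I(\sbl{c,d})\le\Ann([c,\gamma]).
\end{equation}
Reversing the associator and applying the exchange lemma, we obtain
\begin{equation}\label{Eq:Step1}
(m,[y,\gamma],c)=1\qquad\text{for all }m\in I(\sbl{c,d})\text{ and }y\in Q.
\end{equation}

Now let $S=\sbl{c,d}$, $n=[c,E_b]$ and $e\in S$. Since $n\in I(\sbl{c,b})$, we may use \eqref{Eq:Step1} with $b$ in place of $d$ and $T_e$ in place of $\gamma$. This gives $(c,[y,T_e],n)=1$ for all $y$, and the exchange lemma turns it into $(c,[n,T_e],Q)=1$. As $(c,n,Q)=1$ and $nT_e=[n,T_e]\,n$, we get $(c,nT_e,Q)=1$. Applying $T_e\inv$, we see that $cT_e\inv\in\Ann(n)$.

By \eqref{Eq:Step0}, the subloop $\Ann(n)\cap S$ contains $I(S)$. Its image in the group $S/I(S)$ contains all conjugates of the image of $c$. These generate a normal subgroup with cyclic quotient, so $S'\le\Ann(n)$.

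Thus $(m,[c,E_b],y)=1$ for all $m\in S'$ and $b$, $y\in Q$. The exchange lemma gives $(m,[y,E_b],c)=1$, and hence $(S',I,c)=1$. By symmetry, $(S',I,d)=1$.
\end{proof}

We state the next lemma in the generality needed in \S\ref{Sc:Sylow}.

\begin{lemma}\label{Lm:Commute}
Let $W$ be a normal subloop of $Q$ such that $(S',W,S)=1$ for every $2$-generated subloop $S$. For inner mappings, write $\varphi\equiv\psi$ if they agree on $W$.
\begin{enumerate}
\item[(i)] If $S$ is $2$-generated, $s\in S$ and $m\in S'$, then $R_{s,m}\equiv\id$, $E_{ms}\equiv E_s$ and $T_{ms}\equiv T_mT_s$.
\item[(ii)] The restrictions to $W$ of the mappings $E_c$, $c\in Q$, commute with each other.
\item[(iii)] Every element of $I$ commutes with every element of $W$.
\end{enumerate}
In particular, all this holds for $W=I$, and $I$ is commutative.
\end{lemma}

\begin{proof}
By Theorem \ref{Th:Two}, $R_{m,s}=E_m=\id$. By hypothesis, $C_{s,m}\equiv\id$. So \eqref{Eq:C} gives $R_{s,m}\equiv\id$. For the same reason, $L_{s,m}=R_{s\inv,m\inv}\equiv\id$. The rest of (i) now follows from \eqref{Eq:E} and \eqref{Eq:T}.

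Let $S=\sbl{c,d}$ and $\gamma\in\{E_c,T_c\}$. Then $d\gamma=md$ with $m\in S'$, so $E_d^\gamma=E_{md}\equiv E_d$. Hence $E_d$ commutes on $W$ with both $E_c$ and $T_c$, which proves (ii). With $n=[c,E_d]\in S'$, it also gives
\[
T_c\equiv T_c^{E_d}=T_{nc}\equiv T_nT_c.
\]
Thus $T_n\equiv\id$. For each $w\in W$, the subloop $\Fix(T_w)$ therefore contains the generators of $I$. This proves (iii). The last assertion follows from Lemma \ref{Lm:SIS}.
\end{proof}

To prove associativity we work modulo the characteristic subloop
\[
M=\setof{n\in Q}{(Q,n,I)=1}.
\]

\begin{lemma}\label{Lm:Trivial}
Let $\varphi\in\Aut Q$ fix $I$ pointwise. Suppose that $[y,\varphi]\in I$ and $y\in\Ann([y,\varphi])$ for all $y\in Q$. Then $\varphi$ induces the identity on $Q/M$.
\end{lemma}

\begin{proof}
Write $j_y=[y,\varphi]$ and let $u\in I$. Since $I$ is commutative,
\[
(uy)\varphi=u\cdot j_yy=uj_y\cdot y=j_yu\cdot y=j_yR_{u,y}\cdot uy.
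\]
So $j_{uy}=j_yR_{u,y}$. The automorphism $R_{u,y}$ fixes $y$, and $y\in\Ann(j_y)$; hence $y\in\Ann(j_{uy})$. By hypothesis $uy\in\Ann(j_{uy})$ as well, and so $u\in\Ann(j_{uy})$. For fixed $u$, the product $z=uy$ runs through $Q$. Therefore $j_z\in M$ for all $z\in Q$.
\end{proof}

\begin{lemma}\label{Lm:ModM}
Let $u\in I$. Let $S$ be a $2$-generated subloop of $Q$, and let $s\in S$ and $m\in S'$. Then $T_u$, $R_{s,m}$ and $C_{s,m}$ induce the identity on $Q/M$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lm:Commute}, $T_u$ and $R_{s,m}$ fix $I$ pointwise. Since $[y,T_u]\in I\cap\sbl{u,y}'$, Theorem \ref{Th:Two} shows that Lemma \ref{Lm:Trivial} applies to $T_u$.

Next, \eqref{Eq:E} with $x=m\inv$ and $y=s\inv$ reads $E_{sm}=R_{s,m}\inv E_s$. Thus
\[
R_{s,m}=E_sE_{sm}\inv.
\]
Given $y\in Q$, put $n=[y,E_s]$, $z=yE_s=ny$ and $n'=[z,E_{sm}\inv]$. Both $n$ and $n'$ lie in $I$. By Theorem \ref{Th:Two}, $y\in\Ann(n)$ and $z\in\Ann(n')$. In particular $(s,n',z)=1$, so $I(\sbl{s,z})\le\Ann(n')$ by Lemma \ref{Lm:Ann}. As $y=zE_s\inv\in\sbl{s,z}$, we have $n\in I(\sbl{s,z})$. Hence $y=n\ld z\in\Ann(n')$. Now
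\[
yR_{s,m}=n'\cdot ny=n'n\cdot y\qquad\text{and}\qquad(Q,n'n,y)=1.
\]
So Lemma \ref{Lm:Trivial} applies to $R_{s,m}$. Finally, $C_{s,m}=T_s\inv R_{s,m}T_s$ by \eqref{Eq:C}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
We know that $I$ is normal and commutative and that $Q/I$ is Moufang. Since $I\le Q'$, it suffices to prove
\begin{equation}\label{Eq:Final}
(I,I,Q')=1.
\end{equation}

Fix $b\in Q$ and write $n_x=[x,E_b]\in I\cap\sbl{b,x}'$. Let $t$, $c\in Q$. By Lemma \ref{Lm:ModM}, the mappings $T_{n_c}$, $R_{t,n_t}$ and $C_{c,n_c}$ are trivial on $Q/M$. So, modulo $M$, the elements $n_c$ and $t$ commute, and $(n_t,t,c)$ and $(n_c,t,c)$ are trivial. That is, modulo $M$, the mapping $T_t$ fixes $n_c$ and the mapping $R_{t,c}$ fixes both $n_t$ and $n_c$. Formula \eqref{Eq:Cocycle} now shows that
\[
Q\to Q/M,\qquad x\mapsto n_xM
\]
is a homomorphism. Its image is commutative by Lemma \ref{Lm:Commute} and associative by Lemma \ref{Lm:Square}. Hence its kernel contains $Q'$.

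Let $v\in Q'$. Then $n_v\in M$, so $(u,n_v,y)=1$ for all $u\in I$ and $y\in Q$. By the exchange lemma, $(u,n_y,v)=1$. As $b$ and $y$ vary, the elements $n_y$ generate $I$, and \eqref{Eq:Final} follows.
\end{proof}

For the applications we need one fact about the Moufang layer.

\begin{lemma}\label{Lm:Three}
If $Q$ is finite and Moufang, then $|A(Q)|$ is a power of $3$.
\end{lemma}

\begin{proof}
Put $A=A(Q)$ and $N=N(Q)$. By \eqref{Eq:T}, the map $x\mapsto T_x|_N$ is a homomorphism from $Q$ into the group $\Aut N$. Its kernel contains $A$, so $A\cap N$ is central in $A$. By Proposition \ref{Pr:KKP}, cubes and commutators of elements of $A$ lie in $A\cap N$. Any $x$, $y\in A$ therefore generate a group of class at most $2$ with central cubes, in which $(xy)^3=x^3y^3$.

So cubing is an endomorphism of $A$. The associators generate a characteristic subloop of $Q$, which must be $A$, and $(x,y,z)^3=(x^3,y,z)=1$ by Proposition \ref{Pr:Bruck}(ii). Hence $A$ has exponent dividing $3$. Thus $A\cap N$ is a $3$-group, and $|A/(A\cap N)|$ is a power of $3$ by Proposition \ref{Pr:Bruck}(i).
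\end{proof}

\begin{proof}[Proof of Corollary \ref{Cr:Main}]
(i) If $I=Q$, then $Q$ is an abelian group. Otherwise $I=1$ and $Q$ is Moufang. Then either $N(Q)=Q$, or $Q$ is a simple commutative Moufang loop by Proposition \ref{Pr:KKP}. In the latter case $Q$ is cyclic by Proposition \ref{Pr:Bruck}(i).

(ii) The loop $Q/I$ is nilpotent by Proposition \ref{Pr:Bruck}(i), and $I$ is an abelian group.

(iii) By Lemma \ref{Lm:Three}, $Q/I$ is a group, so $A(Q)=I$. If $Q$ is commutative, then $Q'=A(Q)$.
\end{proof}

\section{From abelian extensions to Sylow and Hall subloops}\label{Sc:Sylow}

In this section $Q$ is finite. The essential case of Theorem \ref{Th:Sylow} is the one where $I(Q)$ is a minimal normal subloop whose order is prime to its index. There we obtain a complement as the fixed subloop of a group of inner mappings. The following lemma ensures that this group acts nontrivially on $I(Q)$.

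\begin{lemma}\label{Lm:Coprime}
Suppose that $I(Q)$ is a $p$-group, that $p$ does not divide $|Q/I(Q)|$, and that every $E_t$ fixes $I(Q)$ pointwise. Then $I(Q)=1$.
\end{lemma}

\begin{proof}
Element orders in the diassociative loop $Q/I(Q)$ divide its order, so all $p$-elements of $Q$ lie in $I(Q)$. Thus $Q$ is generated by $I(Q)$ and the $p'$-elements. It suffices to show that $S=\sbl{x,b}$ is a group for every $p'$-element $x$ and every $b$, since then $E_b=\id$ for all $b$.

Suppose not. After replacing $S$ by a quotient, we may assume that $K=I(S)$ is a minimal normal subloop of $S$. It is still true that $K$ is a $p$-group, that $x$ is a $p'$-element, and that every $E_t$ fixes all $p$-elements of $S$. From now on we work inside $S$. By Theorem \ref{Th:Two}, $S'\le N_\mu(S)$. So Lemma \ref{Lm:Commute} applies to $S$ with $W=S'$, and $K$ is central in the group $S'$. We use the following observation twice.

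\smallskip
\noindent $(*)$ \emph{If $y$ is a $p'$-element that commutes with every element of $K$, and $\varphi\in\Inn S$ is trivial on $S/K$, then $y\varphi=y$.}
\smallskip

\noindent Indeed, $y\varphi=zy$ with $z\in K$. Since $zE_y=z$ and $z\in N_\mu(S)$, the subloop $\sbl{z,y}$ is an abelian group. As $zy$ and $y$ have the same order, $z=1$.

By $(*)$, each $E_t$ fixes the $p'$-elements of $S'$, and hence all of $S'$. Let $y$, $t\in S$, let $n=[y,E_t]\in K$, and write $yT_t=my$ with $m\in S'$. Then $(my)E_t=m\cdot ny=n\cdot my$. Since $T_t$ commutes with $E_t$, this gives
\begin{equation}\label{Eq:TFixes}
nT_t=[yT_t,E_t]=n.
\end{equation}

If $\varphi\in\Inn S$, then $t\varphi=m't$ with $m'\in S'$. By Lemma \ref{Lm:Commute}, $T_t^\varphi=T_{m't}$ agrees with $T_t$ on $K$. So $K\cap\Fix(T_t)$ is normal in $S$, and it equals $1$ or $K$. Let $B$ be the subloop of elements commuting with all of $K$. By \eqref{Eq:TFixes}, $E_t=\id$ on $S$ whenever $t\notin B$.

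Any two of $x$, $b$, $xb$ generate $S$. If $B\ne S$, then two of them lie outside $B$, and $S$ is a group by Lemma \ref{Lm:Assoc}(iv). If $B=S$, then $(*)$ shows that $E_b$ and $C_{x,b}$ fix $x$, because both are trivial on the group $S/K$. Again $S$ is a group by Lemma \ref{Lm:Assoc}(iv). In both cases we contradict $K\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Sylow}]
We use induction on $|Q|$. The hypothesis passes to subloops and quotients, and their inner mappings are induced by inner mappings of $Q$. Put $I=I(Q)$.

\emph{The Moufang case.} Suppose that $I=1$. We argue as Kinyon and Kunen \cite{KK} did for extra loops. If $3\notin\pi$, then Propositions \ref{Pr:KKP} and \ref{Pr:Bruck}(i) show that $N(Q)$ has index a power of $3$ and contains every $\pi$-subloop. So the theorems of Sylow and Hall for the group $N(Q)$ give the result. If $3\in\pi$, we apply these theorems to the group $Q/A(Q)$ and take preimages, using Lemma \ref{Lm:Three}.

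\emph{Reduction.} Suppose that $I\ne1$, and choose a minimal normal subloop $K$ of $Q$ inside $I$. By Theorem \ref{Th:Main}, $I$ is an abelian group. Hence $K$ is an elementary abelian $p$-group, and we can arrange $p\in\pi$ unless $|I|$ is a $\pi'$-number. Let $Y/K$ be the Hall $\pi$-subloop of $Q/K$ given by induction. Every $\pi$-subloop of $Q$ is mapped into $Y$ by an inner mapping. If $p\in\pi$, take $P=Y$. If $Y\ne Q$, apply induction to $Y$. We may therefore assume that $p\notin\pi$ and that $|Q/K|$ is a $\pi$-number. By the choice of $K$, this forces $I=K$.

\emph{Existence.} Let $\E=\sbl{E_b\mid b\in Q}$, a normal subgroup of $\Inn Q$. The group $\Inn Q$ acts irreducibly on the $GF(p)$-space $K$. By Lemma \ref{Lm:Commute}(ii), the group induced by $\E$ on $K$ is abelian. Its Sylow $p$-subgroup is normal in an irreducible linear group, hence trivial. The fixed points of $\E$ in $K$ form an $\Inn Q$-invariant subspace, which is proper by Lemma \ref{Lm:Coprime} and so is trivial. By Maschke's theorem, $K$ is the sum of the subspaces $K(E_b-1)=K(E_b-1)^2$. Lemma \ref{Lm:Square} now shows that $K\le N_\mu(Q)$.

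For $\varphi\in\E$, $k\in K$ and $x\in Q$ we have $[x,\varphi]\in K$ and
\[
(kx)\varphi=(k\varphi\cdot[x,\varphi])\,x.
\]
So $\E$ acts on each coset $Kx$ by affine maps. The kernel $O$ of its action on $K$ acts by translations, and is an abelian $p$-group. By the Schur--Zassenhaus theorem, $O$ has a complement $\E_0$ in $\E$, and all complements are conjugate. The $p'$-group $\E_0$ fixes a point of each coset, namely the barycenter of an orbit. This point is unique because $\E_0$ fixes only the identity in $K$. Hence $P=\Fix(\E_0)$ is a subloop of order $|Q/K|$, that is, a Hall $\pi$-subloop.

\emph{Containment.} Let $X$ be a $\pi$-subloop, so that $X\cap K=1$. If $KX\ne Q$, then $X$ and $P\cap KX$ are Hall $\pi$-subloops of $KX$, and we are done by induction. Assume that $KX=Q$, and let $\E_X=\sbl{E_x\mid x\in X}$. Since $X\cong Q/K$ is Moufang, $\E_X$ fixes $X$ pointwise. In particular, $\E_X\cap O=1$.

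For $k\in K\le N_\mu(Q)$ and $y\in Q$ we have $R_{k,y}=E_k=\id$, and $R_{y,k}$ is trivial on $K$ by \eqref{Eq:C}. By \eqref{Eq:E}, $E_{kx}$ and $E_x$ then agree on $K$. Hence $\E=O\E_X$, and $\E_X$ is a complement to $O$. Choose $\varphi\in\E$ with $\E_X^\varphi=\E_0$. Then $X\varphi\le\Fix(\E_0)=P$.
\end{proof}

\begin{corollary}\label{Cr:Lagrange}
Let $Q$ be a finite automorphic loop. The order of every subloop divides $|Q|$, and $Q$ has an element of order $p$ for every prime $p$ dividing $|Q|$.
\end{corollary}

\begin{proof}
Let $X\le Q$. By Theorem \ref{Th:Sylow}, $X$ has a Sylow $p$-subloop, and an inner mapping carries it into a Sylow $p$-subloop of $Q$. So the $p$-part of $|X|$ is at most that of $|Q|$, for every $p$. The second claim follows by applying the first to a nontrivial cyclic subgroup of a Sylow $p$-subloop.
\end{proof}

\section{Open problems}\label{Sc:Problems}

Equation \eqref{Eq:Final} says more than the associativity of $I(Q)$. We have not been able to replace $Q'$ by $Q$ in it.

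\begin{problem}
Does $(I(Q),I(Q),Q)=1$ hold in every automorphic loop $Q$?
\end{problem}

By Theorem \ref{Th:Two}, the next two questions have positive answers for loops with two generators.

\begin{problem}
Is $Q/N_\mu(Q)$ commutative for every automorphic loop $Q$?
\end{problem}

\begin{problem}
Is every automorphic loop an extension of a group by a commutative Moufang loop?
\end{problem}

\end{document}
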